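\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\def\CC{\mathbf{C}}\def\ZZ{\mathbf{Z}}\def\PP{\mathbf{P}}\def\AA{\mathbf{A}}
\def\cO{\mathcal{O}}\def\cE{\mathcal{E}}\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}\def\cP{\mathcal{P}}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fl{\mathfrak{l}}
\def\ft{\mathfrak{t}}\def\fz{\mathfrak{z}}\def\fn{\mathfrak{n}}
\def\fsl{\mathfrak{sl}}
\def\Aut{\operatorname{Aut}}\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}
\def\Sym{\operatorname{Sym}}\def\Jac{\operatorname{Jac}}\def\Lie{\operatorname{Lie}}

\begin{document}

\title{On the symmetric tensors of Mukai varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cotangent bundle of a general Mukai variety of genus
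$7\le g\le 10$ and codimension $11-g$ is an algebraically completely integrable
system. Up to codimension two, its general fibres are Hitchin fibres for one of the groups
$E_8,E_7,F_4,G_2$. We deduce that the algebra of symmetric tensors is a polynomial
ring, and we give its generators. These varieties include the three for which
Dedieu and Manivel found unexpected automorphisms. Up to index two, those
automorphisms are translations of the fibres.
\end{abstract}

\maketitle

\section{Introduction}

For a complex projective manifold $X$ of dimension $n$, the infinitesimal
automorphisms form the degree one part of the Poisson algebra
$$S(X)=\bigoplus_{i\ge0}H^0(X,\Sym^iT_X)=\cO(T^*X).$$
This algebra can be large even if $\Aut(X)$ is finite. For a moduli space of stable
bundles of coprime rank and degree on a curve, Hitchin \cite{H1} showed that
$T^*X$ has a Lagrangian fibration over $\CC^n$, whose general fibres are big open
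subsets of abelian varieties. Beauville, Etesse, H\"oring, Liu and Voisin
\cite{BEHLV} proved the same for intersections of two quadrics. As far as we know,
these are the only Fano manifolds of Picard number one for which this
behaviour has been recorded.

We find it again among Mukai varieties. In genus $7\le g\le10$, these are the smooth
linear sections of a homogeneous variety $M_g\subset\PP(V_g)$. Dedieu and Manivel
\cite{DM} proved that a general section has no automorphisms as soon as a
dimension count predicts it, with three exceptions: codimension $4,3,2$ in genus
$7,8,9$. We add to their list the hyperplane section in genus $10$, so that the
codimension is always
$$k=11-g.$$
The table below collects the relevant data.

\medskip
\begin{center}
\begin{tabular}{c|ccc|clc}
$g$ & $M_g$ & $k$ & $n$ & $G$ & degrees & $\tau$\\ \hline
$7$ & $\mathbf{S}_{10}$ & $4$ & $6$ & $E_8$ & $2,2,2,4,4,6$ & $0$\\
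$8$ & $\mathrm{G}(2,6)$ & $3$ & $5$ & $E_7$ & $1,2,2,3,3$ & $1$\\
$9$ & $\mathrm{LG}(3,6)$ & $2$ & $4$ & $F_4$ & $2,2,2,4$ & $0$\\
$10$ & $G_2/P_2$ & $1$ & $4$ & $G_2$ & $1,1,2,3$ & $2$
\end{tabular}
\end{center}
\medskip

\begin{theorem}\label{main}
Let $X$ be a general linear section of $M_g$ of codimension $k$.
\begin{enumerate}
\item The algebra $S(X)$ is Poisson commutative. It is a polynomial ring on $n$
homogeneous generators, whose degrees are given in the table.
\item The morphism $h:T^*X\to\CC^n$ defined by these generators is flat and
surjective.
\item The general fibre of $h$ is the complement of a closed subset of codimension
at least two in an extension of an abelian variety by $(\CC^*)^\tau$.
\end{enumerate}
\end{theorem}

The generators are explicit, see \eqref{ham}. The theorem gives a common
origin to the exceptional automorphisms.

\begin{coro}\label{aut}
For $X$ as above, a subgroup of index at most two of $\Aut(X)$ acts trivially on
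$S(X)$, and faithfully by translations on the general fibre of $h$. For $g=7$ and
$g=9$ this holds for the whole group, and $\Aut(X)\simeq(\ZZ/2\ZZ)^4$.
\end{coro}

In genus $7$ this corrects \cite[Theorem 5]{DM}, also quoted in \cite{LM}, where only
a subgroup $(\ZZ/2\ZZ)^2$ is found. A second consequence is an analogue of
Hitchin's connection on generalized theta functions.

\begin{coro}\label{conn}
For $g=7$ and $g=9$, cup product with the hyperplane class is an isomorphism
$H^0(X,\Sym^2T_X)\simeq H^1(X,T_X)$. In a family of such general varieties over a
smooth base, the bundle of spaces $H^0(X,\cO_X(\ell))$ carries a flat projective
connection, for every $\ell\ge1$.
\end{coro}

Our last result shows that the codimension $11-g$ is a threshold.

\begin{theorem}\label{other}
Let $X\subset M_g$ be a general linear section of codimension $c$ and of dimension
at least four. Then $T_X$ is big if and only if $c<k$. If $c>k$, then $S(X)$ does not
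contain $\dim X$ algebraically independent commuting elements.
\end{theorem}

The assertion on bigness uses the method of \cite{HLS,FL}, and is known in several
cases \cite{Liu,SZ}. For threefolds, $T_X$ is not big by \cite{HL}. We do not decide
whether $S(X)=\CC$ for $c>k$.

\medskip
The link between these sections and Vinberg's graded Lie algebras is well known
\cite{GSW,DM,LM}. We combine the usual grading of order $k$ with a second one of
order $k+1$, and identify $T^*X$ with an open set in a space of $G$-Higgs bundles on a
weighted projective line. Higgs bundles on such lines were used by Oblomkov and
Yun \cite{OY}. Our space is a parahoric variant of the integrable systems of
Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY}, and the description of
its fibres follows Ng\^o \cite{N1,N2}. The new points are the identification with
$T^*X$, and the proof that its complement contains no divisor. The latter is what
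allows us to compute $S(X)$.

\section{Graded Lie algebra miscellany}

\subsection{Two cyclic gradings}\label{s:gradings}
Set $m=k+1$. Let $G$ be the simply connected group in the table. We write $\fg$ for its Lie
algebra, $r$ for its rank, $R$ for its root system, $W$ for its Weyl group and $\Lambda$ for its
coroot lattice. The algebra $\CC[\fg]^G$ has homogeneous generators $P_d$, which we
index by their degrees. A cocharacter $\mu$ defines a grading
$\fg=\bigoplus_s\fg(s)$, and we set $N_s=\dim\fg(s)$.

Exactly one simple root has coefficient $m$ in the highest root. Its fundamental
coweight $\mu_0$ belongs to $\Lambda$. Reducing the grading of $\mu_0$ modulo $k$ and
modulo $m$, we get
$$\fg=\bigoplus_{i\in\ZZ/k}\fh_i=\bigoplus_{i\in\ZZ/m}\fl_i .$$
Let $H,L\subset G$ be the connected groups with Lie algebras $\fh=\fh_0$ and
$\fl=\fl_0$. Thus $H$ is the centralizer of $\theta=\mu_0(e^{2\pi i/k})$.

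\medskip
\begin{center}\small
\begin{tabular}{c|llll}
$g$ & $N_0,\dots,N_m$ & $\fh$ & $\fl$ & degrees $d$\\ \hline
$7$ & $40,40,30,20,10,4$ & $\fsl_4\times\mathfrak{so}_{10}$ & $\fsl_5^2$ &
$2,8,12,14,18,20,24,30$\\
$8$ & $27,24,18,8,3$ & $\fsl_3\times\fsl_6$ & $\fsl_4^2\times\fsl_2$ &
$2,6,8,10,12,14,18$\\
$9$ & $12,12,6,2$ & $\fsl_2\times\mathfrak{sp}_6$ & $\fsl_3^2$ & $2,6,8,12$\\
$10$ & $4,4,1$ & $\fg_2$ & $\fsl_2^2$ & $2,6$
\end{tabular}
\end{center}
\medskip

We use the following facts from Vinberg's theory and the tables of \cite{V,RLYG}.
\begin{itemize}
\item[(V1)] We have $\fh_1=\CC^k\otimes V_g^*$, and its general element is regular
semisimple.
\item[(V2)] For $g\ne8$, the general element of $\fl_1$ is regular semisimple. For
$g=8$, the space $\fl_1=\CC^4\otimes\CC^4\otimes\CC^2$ consists of pencils of matrices.
Its general element is semisimple, and its stabilizer in $\fl$ is a toral subalgebra of
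dimension three. In this case $\fl_2=\wedge^2\CC^4\otimes\wedge^2\CC^4$.
\item[(V3)] The algebras $\CC[\fh_1]^H$ and $\CC[\fl_1]^L$ are polynomial. Their
degrees are the $d$ divisible by $k$ and by $m$, respectively.
\end{itemize}
The restrictions of the corresponding $P_d$ generate the algebras in (V3).
Indeed they have the right degrees and cut out the nullcone, since the other $P_d$
restrict to zero.

If $z$ is semisimple of degree one, $\ad z$ is bijective on $[z,\fg]$. So all graded
pieces of $[z,\fg]$ have the same dimension. For instance, the centralizer
of a general $v\in\fh_1$ in $\fh$ has dimension $\dim\fh-|R|/k=\tau$.

\subsection{The Hamiltonians}\label{s:ham}
In this subsection $\fg(s)$ refers to $\mu_0$. Let $P\subset H$ be the parabolic
subgroup with Lie algebra $\fh\cap\fg(\le0)$ and nilradical $\fn=\fh\cap\fg(<0)$. Then
$H/P=M_g$ and $T^*M_g=H\times_P\fn$. The quotient of $\fh_1$ by
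$\fh_1\cap\fg(\le1)$ is $\fg(m)$, and it defines the bundle $\cO(1)^{\oplus k}$. So the
section given by a general $v\in\fh_1$ is
$$X=\{\gamma P\in H/P\ :\ \Ad(\gamma^{-1})v\in\fg(\le1)\}.$$

Consider a point of $X$, which we translate to the base point. The conormal space
of $X$ is $[v,\fg(-m)]\subset\fn$. Hence a covector on $X$ is an element $A\in\fn$
modulo $[v,\fg(-m)]$. For $B\in\fg(-m)$ we have
$$\exp(\ad B)(v+A)=v+A+[B,v],$$
because $\fg(s)=0$ for $s<-m$. It follows that $P_d(v+A)$ is a well defined function
on $T^*X$. Using the homogeneous components of $v$ and $A$, put
\begin{equation}\label{lax}
\Phi(x,y)=\sum_{j\ge0}y^jv_{1-kj}+x\sum_{j\ge0}y^jA_{-k-kj}.
\end{equation}
Give $x$ the weight $m$ and $y$ the weight $k$. The component of $\Phi$ in $\fg(s)$
has weight $1-s$, so $P_d(\Phi)$ has weight $d$. Setting $y=1$, we obtain
\begin{equation}\label{ham}
P_d(v+xA)=P_d(v)+\sum_{\substack{mi+kj=d\\ i\ge1,\ j\ge0}}h_{d,i}\,x^i,
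\qquad h_{d,i}\in H^0(X,\Sym^iT_X).
\end{equation}
There are exactly $n$ pairs $(d,i)$, and the values of $i$ are the degrees listed in
the Introduction. The $h_{d,i}$ define a morphism $h:T^*X\to\AA\simeq\CC^n$. We view
a point $a\in\AA$ as a collection of forms $a_d(x,y)$ of weight $d$, with
$a_d(0,1)=P_d(v)$.

\begin{lemma}\label{commute}
The functions $h_{d,i}$ commute.
\end{lemma}

\begin{proof}
The coefficients of $t^j$ in the $P_d(A+tv)$ commute for the Lie--Poisson bracket of
$\fg$ \cite{MF}. By $\theta$-equivariance, the gradient of such a coefficient at
$A\in\fh$ lies in $\fh_j$. In \eqref{ham} only exponents $j=d-i$ divisible by $k$
occur. So these gradients lie in $\fh$, and the restrictions commute for the bracket
of $\fh$. Their pull-backs under the moment map commute on $T^*M_g$. Finally $T^*X$
is the symplectic reduction of the coisotropic subvariety $T^*M_g|_X$, and our functions
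descend to it.
\end{proof}

\subsection{General strategy}
We first bound the dimension of the zero fibre of $h$, which gives flatness. We then
regard \eqref{lax} as a Higgs field on a fixed $G$-bundle, and allow this bundle to
vary. The general fibre becomes a group, and the other bundles contribute only
in codimension two. Every symmetric tensor then extends to this group, and we show that it is
constant there.

\section{The zero fibre}

\begin{prop}\label{flat}
The morphism $h$ is flat and surjective.
\end{prop}

\begin{proof}
Since $h$ is homogeneous and $\dim T^*X=2n$, it suffices to show that the common zero
locus $Z$ of the $h_{d,i}$ has dimension at most $n$.

Consider the algebra of Laurent series $\sum_it^i\xi_i$ with $\xi_i\in\fh_i$.
Conjugation by $\mu_0(t)$ identifies it with $\fg(\!(t^k)\!)$. The terms $t^i\fg(s)$
with $mi\ge s$ define a parahoric subgroup $\mathbf{Q}$ of the corresponding loop
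group. Its Levi factor has Lie algebra $\fl$, and its radical has Lie algebra
$\mathfrak{q}^+$ given by $mi>s$.

All roots have valuation $1/k$ on $tv$, and its centralizer has split rank $\tau$. By
the formula of Kazhdan--Lusztig and Bezrukavnikov \cite{KL,B}, the variety of Iwahori
subalgebras containing $tv$ has dimension
$$\tfrac12\big(|R|/k-r+\tau\big)=26,\ 18,\ 10,\ 6\qquad (g=7,8,9,10).$$
Let $Z'=\{\gamma\mathbf{Q}:\Ad(\gamma^{-1})(tv)\in\mathfrak{q}^+\}$. That variety
contains the whole preimage of $Z'$ in the affine flag variety. The flag variety of
$\fl$ has dimension $20,13,6,2$ respectively, so $\dim Z'\le n$.

Represent a point of $Z$ by $\gamma_0\in H$ and $A\in\Ad(\gamma_0)\fn$. All elements of the
line $v+t^{-1}A$ have the same invariants as $v$. So this line lies in the orbit $G/T$ of $v$,
where $T$ is a maximal torus. On the affine line, $T$-torsors are trivial and maps to
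$T$ are constant. Hence there is a unique polynomial map $\gamma(t^{-1})$ to $G$ with
$$\gamma(0)=1,\qquad\Ad(\gamma^{-1})v=v+t^{-1}A.$$
By uniqueness $\gamma$ is $\theta$-equivariant, so it belongs to our loop group. We
have $\gamma\gamma_0\mathbf{Q}\in Z'$.

The elements of $\mathbf{Q}$ that are polynomial in $t^{-1}$ form the group
$P\exp(t^{-1}\fg(-m))$. By \S\ref{s:ham} we have therefore defined an injection
$Z\to Z'$. It is algebraic on each of countably many constructible subsets,
obtained by bounding the degree of $\gamma$. Thus $\dim Z\le n$.
\end{proof}

\section{The boundary}

\subsection{Higgs bundles}
Let $\cC$ be the weighted projective line with coordinates $x,y$ of weights $m,k$,
considered as a stack. Its coarse space is $\PP^1$. The points
$\infty=\{x=0\}$ and $0=\{y=0\}$ have isotropy groups of orders $k$ and $m$. We have
$$h^1(\cC,\cO(-s))=\#\{(i,j):i,j\ge1,\ mi+kj=s\}.$$
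A cocharacter $\mu$ defines a $G$-bundle $\cE_\mu$ with
$\ad\cE_\mu=\bigoplus_s\fg(s)\otimes\cO(-s)$. Every $G$-bundle on $\cC$ is of this
form, with $\mu$ unique up to $W$ \cite{MT}. We call $\mu$ and $\cE_\mu$
\emph{admissible} if the isotropy actions at $\infty$ and $0$ are conjugate to those
of $\cE_{\mu_0}$. This means that
\begin{equation}\label{adm}
\mu\in(W\mu_0+k\Lambda)\cap(W\mu_0+m\Lambda).
\end{equation}

A \emph{framed Higgs bundle} consists of an admissible bundle $\cE$, a section
$\Phi$ of $\ad\cE\otimes\cO(1)$, and an equivariant identification of the fibre of
$\cE$ at $\infty$ with that of $\cE_{\mu_0}$, taking $\Phi(\infty)$ to $v$. The
forms $P_d(\Phi)$ define a point of $\AA$. Let $\cM_\mu$ be the space of framed Higgs
bundles with $\cE\simeq\cE_\mu$.

The Higgs fields on $\cE_{\mu_0}$ are those of the shape \eqref{lax}, and
$\Aut(\cE_{\mu_0})=P\ltimes\exp(x\fg(-m))$. So \S\ref{s:ham} says exactly that
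$$\cM_{\mu_0}=T^*X.$$

\begin{prop}\label{codim}
If $\mu\notin W\mu_0$, then $\dim\cM_\mu\le2n-2$.
\end{prop}

For the proof, fix an admissible $\mu$ with $\cM_\mu\ne\emptyset$. From now on $\fg(s)$ and
$N_s$ refer to $\mu$. After conjugation, we may assume that $\mu$ induces the grading
$(\fh_i)$ and that $v\in\fg(\le1)$. For $i\ge0$, let
$$e_i=\sum_{j\ge1}\big(N_{mi+kj}-N_{mi+kj+1}\big),\qquad c(\mu)=\sum_{i\ge1}e_i.$$

\begin{lemma}\label{dim}
We have $e_i\ge0$ and $\dim\cM_\mu=2n-c(\mu)$.
\end{lemma}

\begin{proof}
No nonzero nilpotent element commutes with $v$. So $\ad v$ embeds
$\bigoplus_{j\ge1}\fg(-mi-kj-1)$ into $\bigoplus_{j\ge1}\fg(-mi-kj)$, and $e_i\ge0$.
For the same reason
$$(\fh_1\cap\fg(\le1))+[\fh,v]=\fh_1,$$
since the annihilator of the left side lies in $\fg(\le-2)$ and commutes with $v$.

The condition $\Phi(\infty)=v$ is therefore transverse. The Higgs fields on $\cE_\mu$
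with a framing form a smooth variety of dimension
$h^0(\ad\cE_\mu(1))+\dim\fh-\dim\fh_1$. The group $\Aut(\cE_\mu)$ acts freely on it.
Indeed, an automorphism that is trivial at $\infty$ is unipotent, while $\Phi$ is
generically regular semisimple. Thus
$$\dim\cM_\mu=h^0(\ad\cE_\mu(1))-h^0(\ad\cE_\mu)+\dim\fh-\dim\fh_1.$$
By Riemann--Roch, the Euler characteristics of these two bundles are the same for all
admissible $\mu$. Moreover $h^1(\ad\cE_\mu)-h^1(\ad\cE_\mu(1))=c(\mu)$. This vanishes
for $\mu_0$, where the dimension is $2n$.
\end{proof}

\subsection{Two sum rules}
Identify $\fl$ with $\bigoplus_{m\mid s}\fg(s)$. Write $\kappa_\fg(\mu)$ and
$\kappa_\fl(\mu)$ for the traces of $(\ad\mu)^2$ on $\fg$ and on $\fl$.

\begin{lemma}\label{sum}
There is a constant $C$, independent of the admissible $\mu$, such that
$$\sum_{i\ge0}e_i=n,\qquad
\sum_{i\ge1}i(i+1)e_i=\frac{1}{2m^2}\Big(\frac{\kappa_\fg(\mu)}{k}-\kappa_\fl(\mu)\Big)-C.$$
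\end{lemma}

\begin{proof}
Both sums have the form $\sum_{s>0}q(s)N_s$. The series $Q(z)=\sum q(s)z^s$ are
respectively
$$\frac{z^k(1-z)}{1-z^k}\cdot\frac1{1-z^m}\qquad\text{and}\qquad
\frac{z^k(1-z)}{1-z^k}\cdot\frac{2z^m}{(1-z^m)^3}.$$
Both vanish at $0$ and at $\infty$. Since $m=k+1$, both satisfy $Q(1/z)=-Q(z)$. Hence $q$
extends to an even quasi-polynomial with $q(0)=0$, and our sum equals
$\frac12\sum_{s\in\ZZ}q(s)N_s$.

In the first case all poles are simple, so $q$ is the sum of a $k$-periodic and an
$m$-periodic function. By \eqref{adm} the sum does not depend on $\mu$. For $\mu_0$ it
equals $n$.

In the second case, the factor $z^k(1-z)/(1-z^k)$ takes the value $1/k$ at $z=1$, and
the value $-1$ at the other $m$-th roots of unity. Partial fractions give
$$q(s)=\frac{s^2}{m^2}\Big(\frac1k-\mathbf{1}_{m\mid s}\Big)+s\,q_1(s)+q_0(s),$$
where $q_1$ is $m$-periodic, and $q_0$ is the sum of a $k$-periodic and an $m$-periodic
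function. The term $q_0$ contributes a constant. The middle term contributes zero,
because $\mu$ lies in the semisimple algebra $\fl$ and so has trace zero on each $\fl_i$.
\end{proof}

We now assume $\mu$ dominant and different from $\mu_0$, and prove that $c(\mu)\ge2$.

\subsection{Genus $10$}
Here $e_0=N_1$. If $\mu$ is positive on both simple roots, then $N_1\le2$. The same
holds if $\mu$ vanishes on the long simple root. In the remaining case $\mu$ is a multiple
of $\mu_0$ and $N_1=0$. So $c(\mu)=4-e_0\ge2$.

\subsection{Genus $9$}
Since $\dim\fh=24$ and $\dim\fh_1=28$, we have $e_0=N_1-\frac12N_0-2$. Number the simple
roots from $1$ to $4$, the first two being long. Let $I$ be the set of those on which
$\mu$ vanishes. For fixed $I$, the number $N_1$ is largest when $\mu$ takes the value $1$ on the other
simple roots. The values of $N_1-\frac12N_0$ are then the following.
$$\begin{array}{c|cccccccc}
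I&\emptyset&1&2&3&4&12&13&14\\ \hline
 &2&1&2&3&1&-1&4&0
\end{array}$$
$$\begin{array}{c|ccccccc}
I&23&24&34&123&124&134&234\\ \hline
 &3&2&2&-3&0&6&3
\end{array}$$
For $I=\{1,3,4\}$, our $\mu$ is a proper multiple of $\mu_0$, so that in fact $N_1=0$. Hence
$e_0\le2$ in all cases, and $c(\mu)=4-e_0\ge2$.

\subsection{Genus $7$ and $8$}
Normalize the invariant form so that roots have square $2$. Then
$$|\mu_0|^2=km,\qquad\kappa_\fg(\mu)=3km|\mu|^2,\qquad\kappa_\fl(\mu)\le2m|\mu|^2.$$
The inequality holds because the factors of $\fl$ are algebras $\fsl_p$ with $p\le m$.
It is an equality for $\mu_0$, since $\kappa_\fl(\mu_0)=2km^2$.

The lattice $\Lambda$ is even. So \eqref{adm} gives $|\mu|^2\equiv km$ modulo $2k$ and modulo
$2m$, and we can write $|\mu|^2=km(1+2D)$ with $D\in\ZZ$. The point $\mu_0/m$ is a vertex
of the fundamental alcove. Hence the shortest vectors of $W\mu_0+m\Lambda$ are those
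of $W\mu_0$, and $D\ge1$. Applying Lemma \ref{sum} to $\mu$ and to $\mu_0$, we get
$$\sum_{i\ge1}i(i+1)e_i\ \ge\ \frac{|\mu|^2-km}{2m}=kD\ \ge3.$$
In particular $c(\mu)\neq0$.

Suppose that $c(\mu)=1$. Then $e_i=1$ for a single $i\ge1$, and $i(i+1)\ge kD$. This
forces $i\ge2$. Since $e_i>0$, some root takes a value at least $mi+k$ on $\mu$. The
Cauchy--Schwarz inequality yields
$$(mi+k)^2\le2|\mu|^2\le2km+4m\,i(i+1).$$
For $k=3$ this reads $8i\le15$, and for $k=4$ it reads $5i^2+20i\le24$. Both are false.
This completes the proof of Proposition \ref{codim}. \qed

\section{The general fibre}

Let $a\in\AA$ be general. By (V3), and since $v$ is general, $(a_d)$ is a general
collection of forms of weights $d$. Let $\Delta$ be the discriminant of $\fg$ evaluated on
$a$. It is a form of weight $|R|$ that does not vanish at $\infty$. Let $\cM(a)$ be the
set of framed Higgs bundles with invariants $a$. It is not empty, by Proposition
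\ref{flat}.

\subsection{Local analysis}

\begin{lemma}\label{local}
\begin{enumerate}
\item Away from $0$, the form $\Delta$ has $2n-\tau$ zeros, all simple. It is not
divisible by $y$, except for $g=8$, where its order in $y$ is $6$.
\item Two members of $\cM(a)$ are isomorphic on the formal neighbourhood of every point
of $\cC$, compatibly with the framings at $\infty$.
\item The centralizer of $\Phi$ extends at $0$ to a Cartan subalgebra, on which the
isotropy group has no nonzero fixed vector.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Ordinary points.} As $(a_d)$ varies, its value at such a point ranges over
$\fg/\!/G$ if $k\le2$, and over $\{P_2=0\}$ if $k\ge3$. The discriminant is reduced on the
latter, because the quadric $P_2=0$ in a Cartan subalgebra meets the union of the root
hyperplanes transversally in codimension one. By Bertini's theorem the zeros of
$\Delta$ are simple.

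The differential of the discriminant vanishes at nonregular elements of $\fg$. So
$\Phi$ is regular at every ordinary point. By Kostant's theorem $\fg^{\rm reg}\to\fg/\!/G$
is smooth and its fibres are orbits, so (2) follows from Hensel's lemma.

\emph{The point $\infty$.} An equivariant gauge transformation congruent to $1$
modulo $x$ takes $\Phi$ to a series with values in the centralizer $\ft$ of $v$. This
series is determined by $a$, since $\ft\to\fg/\!/G$ is \'etale at $v$.

\emph{The point $0$.} Here $\Phi=\sum_jy^j\Phi_j$ with $\Phi_j\in\fl_{1+j}$. The invariants
of $z=\Phi_0$ are general. If $g\ne8$, then by (V2) and (V3) the element $z$ is regular
semisimple and determined by $a$ up to $L$. We conclude as at $\infty$. Assertion (3)
holds because $\dim\fl=|R|/m$.

Let $g=8$, and let $\fz$ be the centralizer of a general element $z\in\fl_1$. The spaces
$\fl_i$ have dimensions $33,32,36,32$. By (V2) the spaces $\fz_i$ therefore have
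dimensions $3,2,6,2$. So $\fz_1$ is a Cartan subspace, and $\fz_1\oplus\fz_3$ is central in
$\fz$. In particular $\fz_1$ has no nonzero nilpotent element, so every element of $\fl_1$ with
the same invariants as $z$ is $L$-conjugate to $z$. The algebra $\fz_0\oplus\fz_2$ is reductive of
rank $3$ and dimension $9$, with all its root spaces in $\fz_2$. No root is then a sum of
two roots, and $\fz_0\oplus\fz_2=\fsl_2^3$.

We can gauge $\Phi$ equivariantly into $\fz[[y]]$. It becomes the sum of a central term
and of $y(\Psi_1,\Psi_2,\Psi_3)$, with $\Psi_i\in\fsl_2[[y]]$ and $\Psi_i(0)\in\fz_2$. Up
to a unit,
$$\Delta=y^6\det\Psi_1\det\Psi_2\det\Psi_3.$$
We claim that the order is exactly $6$. This is an open condition on $(a_d)$, so one
example suffices. Take a Higgs field $z+y\Phi_1$ on $\cE_{\mu_0}$, where $\Phi_1$ is
general in the piece $\fg(-2)$ of the grading of $\mu_0$. Its coordinate along a root
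vector of $\fz_2$ is nonzero, unless the opposite root vector lies in $\fg(-2)$. Since
$\fl_2=\fg(2)\oplus\fg(-2)$ is irreducible, we can avoid this by replacing $z$ with a
general $L$-translate. This proves the claim.

The $\Psi_i(0)$ are thus regular semisimple. Together with $\fz_1\oplus\fz_3$ they span
the Cartan subalgebra required in (3). The adjoint quotient of $\fz$ is \'etale over
that of $\fg$ at $z$, so $a$ determines the central term and the $\det\Psi_i$. The
$\Psi_i(0)$ are then determined up to the torus $\exp\fz_0$, and (2) follows again by
successive approximation.

Finally, the number of ordinary zeros of $\Delta$ is $|R|/km$ for $g\ne8$, and
$(126-18)/12$ for $g=8$. This equals $2n-\tau$ in each case.
\end{proof}

\subsection{The cameral curve}
The equations $P_d(z)=a_d(x,y)$, with $z\in\ft$ of weight one, define a $W$-cover of
$\PP^1$. Let $\pi:\Gamma\to\PP^1$ be its smooth projective model.

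\begin{lemma}\label{mono}
The curve $\Gamma$ is connected.
\end{lemma}

\begin{proof}
The monodromy group $W'$ is generated by reflections and by two elements whose orders divide
$k$ and $m$. The product of all these generators is $1$. As $k$ and $m$ are coprime,
$W'$ is generated by the reflections it contains.

The product of the $p$ positive roots whose reflections are not in $W'$ is
$W'$-invariant. It defines a form of weight $p$ whose square divides $\Delta$. By
Lemma \ref{local}(1), $p=0$ if $g\ne8$, and $p\le9$ if $g=8$. A proper subsystem of
$E_7$ omits at least $27$ positive roots. So $p=0$ in all cases.
\end{proof}

\subsection{The group structure}
Let $\Jac_\infty(\Gamma)$ be the generalized Jacobian of $\Gamma$ with modulus the reduced
divisor $\Gamma_\infty=\pi^{-1}(\infty)$. Let $\cP'$ be the identity component of
$(\Lambda\otimes\Jac_\infty(\Gamma))^W$. This is a semi-abelian variety.

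The monodromy at $\infty$ fixes a subspace of dimension $\tau$ of $\ft$, so the torus part
of $\cP'$ has dimension $\tau$. By Lemmas \ref{local} and \ref{mono}, and the Euler
characteristic formula for local systems on $\PP^1$,
$$\dim\big(H^1(\Gamma,\CC)\otimes\ft\big)^W=(2n-\tau)+(r-\tau)+r-2r=2(n-\tau).$$
Hence $\dim\cP'=n$.

\begin{prop}\label{fibre}
The fibre $h^{-1}(a)$ is the complement of a closed subset of codimension at least two in
a connected group $\cP$ isogenous to $\cP'$.
\end{prop}

\begin{proof}
Fix a member of $h^{-1}(a)\subset\cM(a)$. Its automorphisms form a group scheme on $\PP^1$, which is
generically a torus. Let $J$ be its group smoothening \cite[\S7.1]{BLR}, which has the
same points over the completed local rings. A global automorphism of the unframed Higgs
bundle gives a $W$-equivariant map $\Gamma\to T$. It therefore lies in $T^W$, which is the centre of $G$.
Because of the framing, $H^0(J)=1$. Thus $\cP=H^1(\PP^1,J)$ is a smooth commutative
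group, with Lie algebra $H^1(\Lie J)$.

All members of $\cM(a)$ are isomorphic at the generic point, since torsors under a torus
over $\CC(\PP^1)$ are trivial. By Lemma \ref{local}(2) they are also isomorphic
locally. So twisting by $J$-torsors gives an algebraic family over $\cP$ in which each
member of $\cM(a)$ occurs exactly once.

For a smooth commutative group scheme on a projective curve that is generically a
torus, the component group of the stack of torsors is a quotient of the monodromy
coinvariants of the cocharacter lattice \cite[\S6]{N1}. Here these coinvariants are
$\Lambda_W$. They vanish, because each root takes the value $1$ on some coroot. So
$\cP$ is connected.

The locus $\cP^\circ$ where the underlying bundle is $\cE_{\mu_0}$ is open, since
$H^1(\ad\cE_{\mu_0})=0$. It maps bijectively, hence isomorphically, onto the smooth
variety $h^{-1}(a)$. In particular $\dim\cP=n$. Pulling back to $\Gamma$ gives a
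homomorphism $\cP\to\cP'$. Its differential is induced by the inclusion of vector bundles
of equal rank
$$\Lie J\subset\big(\pi_*(\ft\otimes\cO_\Gamma(-\Gamma_\infty))\big)^W.$$
Such an inclusion is surjective on $H^1$. So $\cP\to\cP'$ is an isogeny.

Suppose that $\cE_\mu$ occurs in $\cM(a)$, with $\mu$ dominant. The Higgs field takes its
values in $\fg(\le1)$. If $\mu$ exceeded $1$ on a simple root, this space would lie in a
proper parabolic subalgebra, contradicting Lemma \ref{mono}. So $\mu$ belongs to a finite set
independent of $a$. For each such $\mu\ne\mu_0$, the general fibre of $\cM_\mu\to\AA$
has dimension at most $n-2$, by Proposition \ref{codim}. Hence
$\dim(\cP\setminus\cP^\circ)\le n-2$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{lemma}\label{anti}
For very general $a$, all regular functions on $\cP$ are constant.
\end{lemma}

\begin{proof}
This is clear if $\tau=0$, so let $g=8$ or $10$. The functions on a semi-abelian variety
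are spanned by its characters. The characters of $\Jac_\infty(\Gamma)$ are the principal
divisors supported on $\Gamma_\infty$. Through the norm map
$\Lambda\otimes\Jac_\infty(\Gamma)\to\cP'$, a nontrivial character of $\cP'$ gives a nonzero
$W$-invariant principal divisor supported on $\Gamma_\infty$, with coefficients in
$\Lambda^*$.

There are countably many possible divisors. If the lemma fails, one of them is therefore
principal for general $a$. Consider
$$\Sigma=\{(x,z,a)\in\CC^*\times\ft\times\AA\ :\ P_d(z)=a_d(x,1)\text{ for all }d\}.$$
We obtain $\varphi\in\Lambda^*\otimes\CC(\Sigma)^*$ which is invertible and nonconstant
on the general fibre of $\Sigma\to\AA$. After taking its norm, we may assume that $\varphi$
is $W$-invariant.

The variety $\Sigma$ is an affine space bundle over $\CC^*\times Y$, where $Y=\ft$ for $g=10$, and
$Y=\{P_2=0,\ P_6=P_6(v)\}$ for $g=8$. In particular it is smooth. All units on $Y$ are
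constant. For $g=8$ it is enough to see that the divisor at infinity of $Y$ is integral,
that is, that $P_6$ is prime in the factorial ring $\CC[\ft]/(P_2)$. The simple rotation
subgroup of $W(E_7)$ has no nontrivial action on six letters, so it fixes each prime factor of
$P_6$. But it has no invariant of degree between $1$ and $5$ in that ring.

So $W$ acts trivially on the units of $\Sigma$, and $\varphi$ must have a nonzero order
$\chi\in\Lambda^*$ along some prime divisor. This divisor lies over a hypersurface
$\AA_1\subset\AA$, and its stabilizer in $W$ fixes $\chi$. For general $a\in\AA_1$, the
forms $a_d$ then lift to $\ft/W''$, for some maximal parabolic subgroup $W''\subset W$.

Such a lift is a collection of forms whose weights $d''$ are the degrees of $W''$ on
$\ft$, and it has finitely many possible values at $\infty$. The number of parameters is the
number of solutions of $d''=mi+kj$ with $i\ge1$ and $j\ge0$. For $G_2$ this number is $1$. For the
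seven maximal parabolic subgroups of $W(E_7)$ it is at most $3$, the maximum being reached by
$D_6$. This is less than $n-1=\dim\AA_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in S(X)$. By Proposition \ref{fibre}, its restriction to a very general fibre of
$h$ extends to $\cP$. By Lemma \ref{anti} this restriction is constant. So $f$ is a rational function of
the $h_{d,i}$. Since $h$ is faithfully flat, $f$ is a polynomial in them. The other
assertions are Lemma \ref{commute} and Propositions \ref{flat} and \ref{fibre}.
\end{proof}

\section{Automorphisms and deformations}

\begin{proof}[Proof of Corollary \ref{aut}]
The stabilizer of $v$ in $H$ is $T^\theta$. It preserves the $h_{d,i}$, and it acts on
$\cM(a)$ by changing the framing. This amounts to twisting at $\infty$ by an element of the
centralizer of $\Phi$, so it is a translation of $\cP$. The translation is trivial exactly
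when the element extends to an automorphism of the Higgs bundle, that is, when it is central in
$G$. Hence $T^\theta/Z(G)$ embeds in $\Aut(X)$ and acts as stated.

By \cite[Proposition 4]{DM}, every automorphism of $X$ extends to $M_g$. So it comes from
an element of $H$ that multiplies $v$ by a scalar $\lambda$. By (V3), $\lambda^d=1$ for all
degrees $d$ divisible by $k$. This gives $\lambda^k=1$ for $g=7,9$, and $\lambda^{2k}=1$ for
$g=8,10$. The $k$-th roots of unity are realized by the powers of $\theta$, which act trivially on
$M_g$. This gives the assertions on the index.

For $g=9$, the element $\theta$ acts on $\Lambda=\ZZ^4$ by $-1$. For $g=7$ it acts on $\ft$ with
eigenvalues $\pm i$, since $\dim(\ft\cap\fh_1)=4$, so that $\Lambda\simeq\ZZ[i]^4$. In both
cases $T^\theta\simeq\Lambda/(1-\theta)\Lambda\simeq(\ZZ/2\ZZ)^4$.
\end{proof}

\noindent{\it Remark}. The last step of the genus $7$ argument in \cite{DM} assumes that
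an additional involution preserves four given summands of the half-spin representation.
Involutions that commute in $\mathrm{SO}_{10}$ may have anticommuting lifts to
$\mathrm{Spin}_{10}$, and then they permute those summands.

\begin{proof}[Proof of Corollary \ref{conn}]
The zero fibre of $h$ is conical of dimension $n$. So it meets a general cotangent space
only at the origin, and that space maps finitely onto $\AA$. Hence the general fibre
$F\subset\cP$ dominates $X$. The pull-back of $\cO_X(1)$ extends to a big, therefore
ample, line bundle on the abelian variety $\cP$. Let $\eta$ be its Chern class.

Let $0\ne f\in H^0(\Sym^2T_X)$. Its Hamiltonian vector field restricts to a nonzero
constant field $\xi$ on $\cP$. Up to a nonzero factor, the class
$f\cup c_1(\cO_X(1))\in H^1(T_X)\subset H^1(\cO_{T^*X})$ restricts on $F$ to the
contraction $\xi\lrcorner\eta$. This contraction is nonzero in $H^1(\cO_\cP)$, because $\eta$ is ample.
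It stays nonzero on $F$, because the complement has codimension at least two. So cup
product is injective.

The source has dimension $3$ by Theorem \ref{main}. Bott's theorem and the normal sequence give
$h^1(T_X)=k(\dim V_g-k)-\dim\Aut(M_g)=3$. So cup product is bijective.

We now use Hitchin's criterion \cite{H2}, in the form given in \cite[\S2.3]{vGdJ} and
\cite[\S3]{BBMP}. Consider a family with $H^1(\cO_X)=0$ and a line bundle $\mathcal{L}$. A
projective connection on the spaces $H^0(\mathcal{L})$ exists if the Kodaira--Spencer map factors through cup
product with $c_1(\mathcal{L})-\frac12K_X$ on $H^0(\Sym^2T_X)$. It is flat if moreover this
cup product is injective, $H^0(T_X)=0$, and the quadratic tensors commute. All these
conditions hold here.
\end{proof}

\section{Other codimensions}

We prove Theorem \ref{other}. Rational homogeneous varieties have big tangent bundle, and
so has the smooth hyperplane section of $\mathbf{S}_{10}$ \cite{Liu}. The hyperplane section
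of $\mathrm{G}(2,6)$ is homogeneous. In genus $10$ the only other case is $c=1$, where $T_X$ is not big by
Theorem \ref{main}. We may thus assume that $g\le9$, and that $c\ge2$ if $g\le8$.

Now $M=M_g$ has dimension $2m$ and index $2k$. The tangent directions of the lines through
a point form a variety $\mathcal{V}$ of dimension $2m-4$. It is $\mathrm{G}(2,5)$,
$\PP^1\times\PP^3$ or the Veronese surface, with dual defect $2,2,0$ respectively. Since
$c$ lies between this defect and $\dim\mathcal{V}$, the dual variety of
$\PP^c\times\mathcal{V}$ is a hypersurface \cite[Chapter 1, \S5]{GKZ}. Its equation
vanishes on $c+1$ covectors exactly when they fail to cut $\mathcal{V}$ transversally.

This equation has some degree $e$ in the Pl\"ucker coordinates, and it is semi-invariant
under the isotropy group. It therefore defines a map
$$\Sym^e\big(\wedge^{c+1}\Omega_M\big)\to\cO_M\big(-e(c+1)k/m\big).$$
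Composing with $\Omega_X(-c)\to\wedge^{c+1}\Omega_M|_X$, we get
$$\delta\in H^0\big(X,\Sym^eT_X\otimes\cO_X(b)\big),\qquad b=\frac{e(c-k)}{m}.$$
As the equations of $X$, the point and the covector vary, the $c+1$ covectors on $M$ vary
freely. So for general $X$ the divisor $\{\delta=0\}\subset T^*X$ is reduced. Moreover, a general
point $\xi$ of any of its components has a lift to $T^*M$ that kills the affine tangent space
of $\mathcal{V}$ at some line $\ell\subset X$.

That tangent space is the fibre of the positive part of $T_M|_\ell$, and the quotient by the
positive part is trivial. So $\xi$ extends to a section of $\Omega_X|_\ell$. In other words, $\xi$
lies on a complete rational curve in $T^*X$ that maps isomorphically onto $\ell$.

If $c<k$, then $b<0$, and the existence of $\delta$ shows that $T_X$ is big.

Suppose that $c\ge k$. A section of $\Sym^iT_X\otimes\cO_X(-j)$ with $j>0$ vanishes on all these
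curves, so it is divisible by $\delta$. The quotient again has a negative twist. By induction on
$i$, the section is zero. Hence $T_X$ is not big.

If $c>k$, it follows that no nonzero element of $S(X)$ is divisible by $\delta$. So any
dominant morphism $T^*X\to\CC^{\dim X}$ remains dominant on $\{\delta=0\}$, and its general
fibre contains a complete rational curve. If its components commuted, their Hamiltonian fields would
trivialize the tangent bundle of that fibre. This is impossible. \qed

\begin{thebibliography}{BEHLV}

\bibitem[BBMP]{BBMP} T. Baier, M. Bolognesi, J. Martens, C. Pauly,
\emph{The Hitchin connection in arbitrary characteristic}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[BEHLV]{BEHLV} A. Beauville, A. Etesse, A. H\"oring, J. Liu, C. Voisin,
\emph{Symmetric tensors on the intersection of two quadrics and Lagrangian fibration},
Moduli 1 (2024), e4.

\bibitem[B]{B} R. Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag
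manifolds}, Math. Res. Lett. 3 (1996).

\bibitem[BBMY]{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun,
\emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers},
arXiv:2209.14695.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models},
Springer, 1990.

\bibitem[DM]{DM} T. Dedieu, L. Manivel, \emph{On the automorphisms of Mukai varieties},
with an appendix by Yu. Prokhorov, Math. Z. 300 (2022).

\bibitem[FL]{FL} B. Fu, J. Liu, \emph{Normalized tangent bundle, varieties with small
codegree and pseudoeffective threshold}, arXiv:2206.03770.

\bibitem[vGdJ]{vGdJ} B. van Geemen, A. J. de Jong, \emph{On Hitchin's connection},
J. Amer. Math. Soc. 11 (1998).

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants
and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[GSW]{GSW} L. Gruson, S. Sam, J. Weyman, \emph{Moduli of abelian varieties, Vinberg
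$\theta$-groups, and free resolutions}, in Commutative algebra, Springer, 2013.

\bibitem[H1]{H1} N. Hitchin, \emph{Stable bundles and integrable systems},
Duke Math. J. 54 (1987).

\bibitem[H2]{H2} N. Hitchin, \emph{Flat connections and geometric quantization},
Comm. Math. Phys. 131 (1990).

\bibitem[HL]{HL} A. H\"oring, J. Liu, \emph{Fano manifolds with big tangent bundle: a
characterisation of $V_5$}, arXiv:2110.07237.

\bibitem[HLS]{HLS} A. H\"oring, J. Liu, F. Shao, \emph{Examples of Fano manifolds with
non-pseudoeffective tangent bundle}, arXiv:2003.09476.

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag
manifolds}, Israel J. Math. 62 (1988).

\bibitem[Liu]{Liu} J. Liu, \emph{On moment map and bigness of tangent bundles of
$G$-varieties}, arXiv:2202.11433.

\bibitem[LM]{LM} Y. Liu, L. Manivel, \emph{On linear sections of the spinor tenfold II},
arXiv:2504.21056.

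\bibitem[MT]{MT} J. Martens, M. Thaddeus, \emph{Variations on a theme of Grothendieck},
Compos. Math. 152 (2016).

\bibitem[MF]{MF} A. Mishchenko, A. Fomenko, \emph{Euler equations on finite-dimensional Lie
groups}, Math. USSR Izv. 12 (1978).

\bibitem[N1]{N1} B. C. Ng\^o, \emph{Fibration de Hitchin et endoscopie},
Invent. Math. 164 (2006).

\bibitem[N2]{N2} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie},
Publ. Math. IH\'ES 111 (2010).

\bibitem[OY]{OY} A. Oblomkov, Z. Yun, \emph{Geometric representations of graded and rational
Cherednik algebras}, Adv. Math. 292 (2016).

\bibitem[RLYG]{RLYG} M. Reeder, P. Levy, J.-K. Yu, B. Gross, \emph{Gradings of positive rank
on simple Lie algebras}, Transform. Groups 17 (2012).

\bibitem[SZ]{SZ} F. Shao, G. Zhong, \emph{Bigness of tangent bundles and dynamical rigidity
of Fano manifolds of Picard number 1}, with an appendix by J. Liu, arXiv:2311.15559.

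\bibitem[V]{V} E. Vinberg, \emph{The Weyl group of a graded Lie algebra},
Math. USSR Izv. 10 (1976).

\end{thebibliography}

\end{document}
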